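\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,indentfirst}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\def\R{{\bf R}}\def\Z{{\bf Z}}\def\Q{{\bf Q}}\def\F{{\bf F}}\def\C{{\bf C}}
\def\T{{\cal T}}\def\Sg{\Sigma}\def\th{\theta}\def\ep{\epsilon}
\def\hi{\hat\imath}\def\ii{\sqrt{-1}}
\def\saw#1{(\!(#1)\!)}
\def\hb{\hfill\vrule height0.18cm width0.14cm\medskip}
\def\st#1{\medskip{\bf #1}}

\title{A linear lower bound for the number of symmetric closed characteristics
on compact convex symmetric hypersurfaces in ${\bf R}^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Let $\Sigma$ be a smooth compact strictly convex hypersurface in ${\bf R}^{2n}$
with $\Sigma=-\Sigma$. It is conjectured that at least $n$ closed characteristics on
$\Sigma$ are symmetric with respect to the origin, while the published lower bound is
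two. We prove that there are always at least $(15n+33)/49$ of them, hence more than
$3n/10$. No non-degeneracy, pinching or finiteness hypothesis is made. We reach the
conjectured number $n$ only under a non-resonance condition on the shortest symmetric
closed characteristic.}
\end{abstract}

\section{Introduction and main results}

This paper concerns the number of closed characteristics that inherit the central
symmetry of a convex hypersurface. For $n\ge2$, let $\mathcal{SH}(2n)$ be the set of
compact $C^\infty$ hypersurfaces $\Sg\subset\R^{2n}$ that bound a convex body, have
positive curvature, and satisfy $\Sg=-\Sg$. Let $H$ be the square of the gauge function
of $\Sg$ and let $J$ be the standard symplectic matrix. A {\it closed characteristic} on
$\Sg$ is a periodic solution of
\begin{equation}\label{1.1}
\dot y=JH'(y),\qquad H(y)=1 .
\end{equation}
It is {\it symmetric} if $y(\R)=-y(\R)$. In that case $y(t+a)=-y(t)$, where $2a$ is the
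minimal period, and we call $a$ the {\it half period}. Let $\T_s(\Sg)$ be the set of
symmetric closed characteristics, two being identified when they have the same image.
Equivalently, $\T_s(\Sg)$ is the set of simple non-contractible closed Reeb orbits on
the projective space $\Sg/\pm1$.

The following conjecture is the convex, centrally symmetric case of a problem posed by
M. Abreu, H. Liu and L. Macarini in \cite{ALM}:
\begin{equation}\label{1.2}
{}^\#\T_s(\Sg)\ge n,\qquad\forall\,\Sg\in\mathcal{SH}(2n).
\end{equation}
M. Girardi \cite{Gir} found one symmetric closed characteristic in 1984, and
G. Dell'Antonio, B. D'Onofrio and I. Ekeland \cite{DDE} found an elliptic one in 1992.
D. Zhang \cite{Zha} proved ${}^\#\T_s(\Sg)\ge2$, and \cite{ALM} extended this bound to
dynamically convex hypersurfaces. See also \cite{LL}, and see \cite{Wan,LLWZ} for
hypersurfaces with exactly $n$ closed characteristics. To our knowledge, no
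unconditional bound growing with $n$ has been available.

Much more is known about the total number of closed characteristics. After the bound
$[n/2]+1$ of Y. Long and C. Zhu \cite{LZ}, the bound $n$ was proved for $\Sg=-\Sg$ in
\cite{LLZ}, for free cyclic symmetries in \cite{Liu}, and without symmetry by
E. \c{C}ineli, V. Ginzburg and B. G\"urel \cite{CGG}. These proofs start by assuming that
there are only finitely many closed characteristics, which is not permitted in
(\ref{1.2}). For instance, the ellipsoid whose coordinate circles have periods
$1,2,4,\dots,2^{n-1}$ is filled with closed characteristics, and exactly $n$ of them are
symmetric.

Our main result is the following.

\st{Theorem 1.1.} {\it For every $\Sg\in\mathcal{SH}(2n)$ we have
$$ {}^\#\T_s(\Sg)\ge\frac{15n+33}{49}. $$
In particular, ${}^\#\T_s(\Sg)\ge[\frac{3n}{10}]+1$.}\medskip

The proof gives two further results. For a symmetric closed characteristic $y$ with half
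period $a$, let $\gamma$ be the fundamental solution of $\dot z=JH''(y(t))z$. We call
$M=-\gamma(a)$ the {\it twisted monodromy} of $y$.

\st{Theorem 1.2.} {\it If ${}^\#\T_s(\Sg)<+\infty$, then exactly one element of
$\T_s(\Sg)$ has the least period. Its twisted monodromy is diagonalizable, with
eigenvalues $1,1,e^{\pm2\pi\ii\th_2},\dots,e^{\pm2\pi\ii\th_n}$, where
$0<\th_i<\frac12$.}\medskip

Call two irrational numbers $\th,\th'$ {\it equivalent} if $1,\th,\th'$ are linearly
dependent over $\Q$.

\st{Theorem 1.3.} {\it In Theorem 1.2, suppose that the irrational numbers among
$\th_2,\dots,\th_n$ fall into $\varrho$ equivalence classes. Then
${}^\#\T_s(\Sg)\ge\varrho+1$. In particular, (\ref{1.2}) holds if $\th_2,\dots,\th_n$ are
irrational and pairwise inequivalent.}

\st{Remark 1.4.} (i) We do not prove (\ref{1.2}) in general. Theorem 1.1 establishes the
conjectured linear growth, with a smaller constant.

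(ii) We start from the key idea of H. Liu's paper \cite[Proposition 4.3]{Liu}: for a
symmetric orbit, convexity and the Bott formula for the Maslov $(P,\omega)$-index bound
$i+2S^+-\nu$ from below, even if the orbit is degenerate. Lemma 2.1 is a half period form
of that estimate. It creates a gap in degrees at the common index jumps of \cite{LZ}.
We combine the gap with a uniform vanishing lemma and Smith theory to show that all
sublevel sets are homology spheres away from the prime $2$. This scheme is adapted from
\cite{CGG}, where it is carried out in symplectic homology using \cite{SZ}. The
ellipticity in Theorem 1.2 goes back to \cite{DDE}.

(iii) The symmetric variational problem sees only odd iterates. Their indices do not
determine the number of Floquet multipliers, because of the duplication formula for the
sawtooth function. The new step is Proposition 5.3, an exact relation among the iterates
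of orders $2,4,8,\dots$. We derive it from the classical congruence between degrees and
Euler classes of equivariant maps of spheres (cf. \cite{tD}), together with theorems of
Koblitz--Ogus and Vinogradov.\medskip

Section 2 contains the index estimates and Section 3 the variational setting. In Section
4 we determine the homology of the sublevel sets and prove Theorem 1.2. Theorems 1.1 and
1.3 are proved in Section 5.

We write $[x]$ for the integer part of $x$ and $\|x\|$ for its distance to $\Z$. We put
$\saw{x}=x-[x]-\frac12$ for $x\notin\Z$ and $\saw{x}=0$ for $x\in\Z$. The letter $u$
denotes the generator of $H^2(BS^1;\Z)$. The empty set counts as a sphere of dimension
$-1$.

\section{Index theory for symmetric closed characteristics}

By a {\it step function} we mean an even function $g$ on $\R/\Z$ that is locally constant
off a finite set and equals the mean of its one-sided limits at every point. Let
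$\langle\th\rangle$ be the unit point mass at $\th$ minus the unit point mass at $-\th$.
The derivative of $g$ is a finite sum $dg=\sum_\th\sigma(\th)\langle\th\rangle$. Counting
lattice points gives, for every integer $m\ge1$,
\begin{equation}\label{2.1}
B_m(g):=\sum_{k\in\Z/m\Z}g(k/m)=m\int_0^1g+2\sum_\th\sigma(\th)\saw{m\th}.
\end{equation}

Let $y$ solve (\ref{1.1}) with $y(t+a)=-y(t)$, and put $M=-\gamma(a)$. Since $H''$ is
even, $-\gamma(ma)=M^m$ for odd $m$. By homogeneity, $M$ is the identity on the
symplectic plane spanned by $y(0)$ and $\dot y(0)$. For $|\th|<\frac12$ consider the
Hermitian form
$$ Q_\th(v)=\int_0^a\big(H''(y)^{-1}Jv\cdot Jv+Jv\cdot\Pi v\big)\,dt $$
on the $\C^{2n}$-valued $L^2_{loc}$ functions with $v(t+a)=-e^{2\pi\ii\th}v(t)$. Here
$\Pi v$ is the primitive of $v$ satisfying the same condition. Let $b(\th)$ be the Morse
index of $Q_\th$. This is the Maslov $(P,\omega)$-index of $\gamma|_{[0,a]}$ for
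$P=-I_{2n}$ and $\omega=e^{2\pi\ii\th}$.

We recall the following facts from \cite[Chapter I]{Eke} and \cite[Chapters 9 and 15]{Lon};
see also \cite[Section 2]{Liu}. The function $b$ is even. The nullity of $Q_\th$ is
$\nu^\th=\dim\ker(M-e^{2\pi\ii\th})$. Moreover
$$ b(\th\pm0)=b(\th)+S^\pm(\th),\qquad 0\le S^\pm(\th)\le\nu^\th, $$
where $S^\pm(\th)$ are the splitting numbers of $M$ at $e^{2\pi\ii\th}$. If the
eigenvalue $1$ of $M$ has algebraic multiplicity $2n_0$, the list of splitting numbers of
the basic normal forms gives
\begin{equation}\label{2.2}
S^+(0)\le n_0,\qquad \nu^0-S^+(0)\le n_0,\qquad
\sum_{0<\th<1/2}\big(S^+(\th)+S^-(\th)\big)\le n-n_0 .
\end{equation}
Convexity also gives
\begin{equation}\label{2.3}
b(\tfrac12-0)\ge n .
\end{equation}
Indeed, for $\th$ near $\frac12$ the boundary condition allows
$v(t)=e^{\ii\eta t}\xi$ with $\eta\ne0$ small. If $\xi$ lies in the appropriate
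$n$-dimensional eigenspace of $J$, then $Jv\cdot\Pi v=-|v|^2/|\eta|$, so $Q_\th(v)<0$.

Let $\bar b$ be the step function that agrees with $b$ almost everywhere. The {\it mean
index} $\hi=\int_0^1\bar b$ is positive by (\ref{2.3}). For odd $m$, let $i(m)$, $\nu(m)$
and $S(m)$ be the numbers $b(0)$, $\nu^0$ and $S^+(0)$ of the iterate $y^m=(y,ma)$.
Bott's formula expresses each of them as the sum of the corresponding numbers of $(y,a)$
over $\th=k/m$, $|k|<m/2$. It also shows that $y^m$ has mean index $m\hi$. Therefore
\begin{equation}\label{2.4}
i(m)\equiv i(1)\pmod 2,\qquad i(m)+S(m)=B_m(\bar b).
\end{equation}

\st{Lemma 2.1.} {\it For every odd $m\ge1$,}
$$ i(m)+2S(m)-\nu(m)\ge0,\qquad m\hi-n\le i(m)\le i(m)+\nu(m)\le m\hi+n . $$

{\bf Proof.} Replacing $a$ by $ma$, we may take $m=1$. Let $s$ be the sum in (\ref{2.2}).
By (\ref{2.3}) and (\ref{2.2}),
$$ i(1)+S(1)+s\ge b(\tfrac12-0)\ge n\ge\nu(1)-S(1)+s, $$
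which is the first assertion. By (\ref{2.1}) and (\ref{2.4}) we have
$|i(1)+S(1)-\hi|\le s$. Together with (\ref{2.2}) this gives the second.\hb

Let $\Theta$ be the set of $\th\in(0,\frac12)$ with $\nu^\th\ne0$. The next lemma is the
form of the index jump of \cite{LZ} that we need.

\st{Lemma 2.2.} {\it For each $L$ there is $\ep>0$ with the following property. Let $m>L$
be even, let $\|m\th\|<\ep$ for all $\th\in\Theta$, and let $|m\hi-2N|<\ep$ with
$N\in\Z$. Then for all odd $l$ with $1\le l\le L$,}
$$ i(m+l)=2N+i(l),\qquad i(m-l)+\nu(m-l)=2N-\big(i(l)+2S(l)-\nu(l)\big)\le2N . $$

{\bf Proof.} For small $\ep$ we have $m\th\in\Z$ for every rational $\th\in\Theta$. Hence
$\nu(m\pm l)=\nu(l)$ and $S(m\pm l)=S(l)$. For irrational $\th$, the sawtooth function is
continuous at $\pm l\th$. So by (\ref{2.1}) the integer $B_{m\pm l}(\bar b)$ is close to,
and hence equal to, the integer $2N\pm B_l(\bar b)$. Now apply (\ref{2.4}) and Lemma
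2.1.\hb

\section{Variational properties for symmetric closed characteristics}

From now on we assume that $\T_s(\Sg)=\{y_1,\dots,y_q\}$ is finite, with half periods
$a_1\le\dots\le a_q$. A subscript $j$ on an object of Section 2 refers to $(y_j,a_j)$.

Let $E$ be the space of $v\in L^2_{loc}(\R,\R^{2n})$ with $v(t+1)=-v(t)$. The group
$S^1=\R/2\Z$ acts on $E$ by translation. With $H^*$ the Fenchel transform of $H$, define
for $a>0$
$$ F_a(v)=\int_0^1\Big(H^*(-Jv)+\frac a2\,Jv\cdot\Pi v\Big)dt,\qquad
X_a=\{v\in E\mid F_a(v)<0\}. $$
The invariant open cones $X_a$ increase with $a$ and are empty for small $a$. A point $v$
is critical for $F_a$ exactly when $x=\Pi v$ solves $\dot x=aJH'(x)$. Thus nonzero
critical points exist exactly when $a=ma_j$ with $m$ odd, and they correspond to the
iterates $y_j^m$. We call these values of $a$ {\it critical} and all others {\it regular}.
We write $c\pm$ for a regular value slightly above or below $c$.

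The subgroup $\Z_2\subset S^1$ acts freely on $X_a$. For odd $k$, the points fixed by
$\Z_k$ are the functions $v(t)=w(kt)$ with $w\in E$, and $F_a(v)=F_{a/k}(w)$. Hence
\begin{equation}\label{3.1}
X_a^{\Z_k}\cong X_{a/k}\qquad(k\mbox{ odd}),
\end{equation}
where $S^1$ acts on the right side through the $k$-th power map.

We use the finite dimensional reduction of Ekeland and Hofer \cite{EH} (see also
\cite{BBLM}), in which the boundary condition plays no role. Fix a large $A$. For
$a\le A$, the functional $F_a$ is uniformly convex along all sufficiently high Fourier
modes. Minimizing over these modes gives a $2$-homogeneous $C^1$ function $f_a$ on a
finite dimensional representation of $S^1$. The linear homotopy along the high modes
gives an equivariant homotopy equivalence $X_a\simeq\{f_a<0\}$.

We have $\partial_af_a<0$ at nonzero points where $f_a\le0$. So the equation
$f_{\psi(v)}(v)=0$ defines a $C^1$ function $\psi$ on the part of the unit sphere where
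$f_A<0$. It is proper as a map to $(0,A)$, it is smooth near its critical points, and
$X_a\simeq\{\psi<a\}$. Its critical orbits are the $y_j^m$, with value $ma_j$, index
$i_j(m)$, and nullity $\nu_j(m)-2$ transverse to the orbit. Smith theory and the
localization theorem (cf. \cite{Bre,tD}) will always be applied to these finite
dimensional models.

Let $O$ be the set of critical points of $F_c$ belonging to $y_j^m$, where $c=ma_j$. For
a field $\F$ put
$$ C_*(y_j^m;\F)=H_*(X_c\cup O,X_c;\F),\qquad
\bar C_*(y_j^m)=H_*^{S^1}(X_c\cup O,X_c;\Q). $$
The isotropy group $\Z_m$ has odd order, so it preserves all orientations. Equivariant
Gromoll--Meyer theory (\cite{GM}; cf. \cite{LL}) therefore gives the following.

\st{Lemma 3.1.} {\it Write $i=i_j(m)$ and $\nu=\nu_j(m)$.

(i) The groups $H_*(X_{c+},X_{c-};\F)$ and $H_*^{S^1}(X_{c+},X_{c-};\Q)$ are the direct
sums of the local groups of the iterates at level $c$. The integral homology of each
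$X_a$ is finitely generated.

(ii) $C_*(y_j^m;\F)$ has Euler characteristic zero and vanishes outside the degrees
$[i,i+\nu-1]$. The group $\bar C_*(y_j^m)$ vanishes outside $[i,i+\nu-2]$, and $u$ acts
on it by zero.

(iii) If $C_i(y_j^m;\F)\ne0$ for some $\F$, then $y_j^m$ is a local minimum on its
characteristic manifold and $\bar C_*(y_j^m)$ is $\Q$ in degree $i$. If
$C_{i+\nu-1}(y_j^m;\F)\ne0$, then it is a local maximum there and $\bar C_*(y_j^m)$ is
$\Q$ in degree $i+\nu-2$.

(iv) If $m'$ divides $m$ and $\nu_j(m')=\nu$, then
$\bar C_{*+i}(y_j^m)\cong\bar C_{*+i_j(m')}(y_j^{m'})$.}\medskip

The next lemma is an elementary counterpart of the uniform vanishing of symplectic
homology used in \cite{CGG}.

\st{Lemma 3.2.} {\it There is $C>0$ such that, for every $a>0$, the set $X_{a+C}$ is
nonempty and the inclusion $X_a\to X_{a+C}$ is null-homotopic.}

{\bf Proof.} Rescaling time identifies $X_a$ with the set of $w\in L^2([0,a],\R^{2n})$ such
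that
$$ \Phi(w)=\int_0^a\Big(H^*(-Jw)+\frac12Jw\cdot\Pi w\Big)dt<0,\qquad
\Pi w(t)=\int_0^tw-\frac12\int_0^aw . $$
Extension by zero preserves $\Phi$. The inclusion is homotopic to extension by zero:
first include $X_a$ in $X_s$, then extend by zero, and let $s$ run from $a+C$ to $a$.

Fix $\xi\ne0$ and let $w_0(t)=e^{2\pi Jt/C}\xi$ on $[0,C]$. Then $\int w_0=0$, and
$\Phi(w_0)<0$ if $C$ is large. Since $\int w_0=0$, the concatenation of $(1-s)w$ and
$sw_0$ has value $(1-s)^2\Phi(w)+s^2\Phi(w_0)$. This is negative for $w\in X_a$ and
$0\le s\le1$, so we obtain the required null-homotopy.\hb

In particular $\psi$ attains a minimum, so $q\ge1$. After dilating $\Sg$ we assume
$a_1=1$.

\section{The sublevel sets and the shortest orbit}

Fix an even integer $K$ such that $K\th\in\Z$ for all rational $\th\in\bigcup_j\Theta_j$.
A positive integer is {\it admissible} if it is prime to $K$. Fix also a finite family
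$\Xi$ of real numbers containing
$$ \frac1K,\qquad\frac1{2a_j},\qquad\frac{\hi_j}{2a_j},\qquad
\frac\th{a_j}\quad(\th\in\Theta_j,\ 1\le j\le q). $$
We shall enlarge $K$ and $\Xi$ finitely many times. A real number $T$ is
{\it $\ep$-recurrent} if $T>1/\ep$ and $\|T\xi\|<\ep$ for all $\xi\in\Xi$. By almost
periodicity, the $\ep$-recurrent numbers have bounded gaps. We say {\it recurrent} for
$\ep$-recurrent with $\ep$ sufficiently small.

For recurrent $T$, let $m_j$ be the even integer nearest to $T/a_j$, and let $N_j$ be the
integer nearest to $T\hi_j/(2a_j)$. Then $T$ is regular. The iterates with levels in
$[T-C-3,T+C+3]$ are of the form $y_j^{m_j\pm l}$ with $l$ bounded independently of $T$. We
call them {\it upper} or {\it lower} according to the sign. Lemmas 2.1, 2.2 and 3.1 give
two facts.

(a) The groups $C_*$ of an upper iterate of $y_j$ lie in degrees $\ge2N_j$, and those of
a lower iterate lie in degrees $\le2N_j-1$.

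(b) All these degrees lie within a distance of $2N_j$ that is bounded independently of
$T$. So if iterates of $y_j$ and $y_{j'}$ have nonzero groups in equal or adjacent
degrees, then $\hi_j/a_j=\hi_{j'}/a_{j'}$ because $T$ is large, and hence $N_j=N_{j'}$.

\st{Proposition 4.1.} {\it For recurrent $T$, the space $X_T$ is an integral homology
sphere. For every regular $a$, the space $X_a$ is a $\Z[\frac12]$-homology sphere of odd
dimension $2d(a)-1\ge-1$.}

{\bf Proof.} Use coefficients in any field and suppose $\tilde H_k(X_T)\ne0$. By Lemma
3.2, this group embeds in $H_k(X_T,X_{T-C})$ and is a quotient of $H_{k+1}(X_{T+C},X_T)$.
So some lower iterate has $C_k\ne0$ and some upper iterate has $C_{k+1}\ne0$. By (a) and
(b), $k=2N_j-1$ for some $j$. Thus $\tilde H_*(X_T)$ lies in odd degrees. Since
$\chi(X_T)=0$ by Lemma 3.1, its total dimension is one. This holds over every field,
which proves the first assertion.

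Now let $p$ be an odd prime and let $I$ be an open interval of regular values containing
$a$. For large $k$ the interval $p^kI$ contains a recurrent $T$. By (\ref{3.1}),
$X_a\simeq X_{T/p^k}$ is the fixed set of $\Z_{p^k}$ in $X_T$. By Smith's theorem it is a
mod $p$ homology sphere. Its dimension is odd because $\chi(X_a)=0$. Finite generation
completes the proof.\hb

The circle acts on $X_a$ without fixed points, so
$H^*_{S^1}(X_a;\Q)=\Q[u]/(u^{d(a)})$. Hence $d$ is non-decreasing, and at a critical level
$c$,
$$ H^*_{S^1}(X_{c+},X_{c-};\Q)\cong(u^{d(c-)})/(u^{d(c+)}). $$
Since $u$ acts on this group by zero, $d(c+)-d(c-)\le1$. Consequently
$\chi_j(m):=\dim\bar C_*(y_j^m)$ is $0$ or $1$. The function $d$ jumps at $c$ exactly when
some iterate at level $c$ has $\chi_j(m)=1$. That iterate is then unique, and its class
has degree $2d(c-)$. Every orbit at level $1$ is a minimum of $\psi$ and has
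$\chi_j(1)=1$. Therefore
\begin{equation}\label{4.1}
a_j>1\qquad\mbox{for }j\ge2 .
\end{equation}

By Lemma 3.1(iv), $\chi_j(m)$ depends only on $\gcd(m,K)$. M\"obius inversion gives
integers $\varepsilon_{j,r}$, indexed by the odd divisors $r$ of $K$, with
$\chi_j(m)=\sum_{r\mid m}\varepsilon_{j,r}$. They may be negative, but
$\sum_r\varepsilon_{j,r}$ is a value of $\chi_j$. So
\begin{equation}\label{4.2}
q_*:=\sum_{j,r}\varepsilon_{j,r}\le q .
\end{equation}
Put $\rho_{j,r}=1/(ra_j)$. By (\ref{4.1}) we have $\rho_{j,r}<1$, except that
$\rho_{1,1}=1$, and $\varepsilon_{1,1}=1$. Let $\Omega(t)$ be the number of odd positive
integers below $t$, plus $\frac12$ if $t$ is itself an odd integer. At critical levels,
define $d$ as the mean of its one-sided limits. Then
\begin{equation}\label{4.3}
d(t)=\sum_{j,r}\varepsilon_{j,r}\,\Omega(t\rho_{j,r}).
\end{equation}

For $0<\rho\le1$, let $g_\rho$ be the step function on $[-\frac12,\frac12]$ that equals
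$1$ where $1-2|\th|<\rho$ and $0$ where $1-2|\th|>\rho$. Thus $g_1\equiv1$ and
$\int g_\rho=\rho$. Counting the integers $l=m-2k$ with $|l|<m\rho$ gives
\begin{equation}\label{4.4}
B_m(g_\rho)=2\Omega(m\rho)\quad(m\mbox{ odd}),\qquad
B_m(g_\rho)=1+2\sum_{k\ge1}\Omega(m\rho/2^k)\quad(m\mbox{ even}).
\end{equation}
Define
$$ g=\sum_{j,r}\varepsilon_{j,r}\,g_{\rho_{j,r}},\qquad \delta=\bar b_1-g . $$
Add the jump points of $g$ to $\Xi$, and enlarge $K$ so that it is a multiple of the
denominators of the rational ones.

\st{Proposition 4.2.} {\it We have $B_m(\delta)=0$ for every admissible $m$. Moreover
$\nu_1(1)=2$ and $S_1(1)=1$, and
$$ \bar b_1=\sum_{i=1}^ng_{\beta_i},\qquad \beta_1=1,\qquad
\beta_i=1-2\th_i\in(0,1)\quad(i\ge2), $$
where $M_1$ is diagonalizable with eigenvalues $1,1,e^{\pm2\pi\ii\th_i}$, $2\le i\le n$.}

{\bf Proof.} Since $y_1$ is a minimum, $i_1(1)=0$ and $\bar C_*(y_1)$ is $\Q$ in degree
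$0$. Let $m$ be admissible. By Lemma 3.1(iv), $\bar C_*(y_1^m)$ is $\Q$ in degree
$i_1(m)$. So $2d(m)=i_1(m)+1$. Also $S_1(m)=S_1(1)$. Now (\ref{2.4}), (\ref{4.3}) and
(\ref{4.4}) give
$$ B_m(\delta)=S_1(1)-1 . $$
By (\ref{2.1}) this forces $\int\delta=0$. If $T$ is an $\ep$-recurrent integer, then $K$
divides $T$, so $T-1$ is admissible. Formula (\ref{2.1}) then gives
$B_{T-1}(\delta)=-B_1(\delta)+O(\ep)$. Hence $S_1(1)=1$ and $B_m(\delta)=0$.

Thus $b_1(+0)=1$, and (\ref{2.3}) yields
$\sum_{0<\th<1/2}(S^+(\th)-S^-(\th))\ge n-1$. Comparing with (\ref{2.2}), where $n_0\ge1$,
we get $n_0=1$, $S^-=0$ on $(0,\frac12)$, and $\sum_{0<\th<1/2}S^+(\th)=n-1$. Since
$S^+(\th)\le\nu^\th$, the corresponding eigenspaces, their conjugates and the fixed plane
fill $\C^{2n}$. So $S^+(\th)=\nu^\th$ on $(0,\frac12)$, and the remaining assertions
follow.\hb

{\bf Proof of Theorem 1.2.} Combine (\ref{4.1}) with Proposition 4.2.\hb

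We compare $d$ with the counting function of the linearized flow along $y_1$,
$$ d^*(t)=\sum_{i=1}^n\Omega(t\beta_i). $$
On $(0,\frac12)$ we have $b_1(\th)+\nu_1^\th=b_1(\th+0)$. So Bott's formula gives
\begin{equation}\label{4.5}
i_1(m)+\nu_1(m)=2d^*(m+)\qquad\mbox{for all odd }m .
\end{equation}

\st{Lemma 4.3.} {\it (i) $d(t)\le d^*(t)+n$ for all $t>0$.

(ii) $d(\ell+)\le d^*(\ell+)$ if $\ell=1$ or $\ell$ is an odd prime, admissible or not.}

{\bf Proof.} (i) By (\ref{4.3}), the limit $\Lambda=\lim_{t\to\infty}2d(t)/t$ exists.
Suppose $\chi_j(m)=1$ for some $m$, and hence for infinitely many $m$. For these $m$,
$$ i_j(m)\le2d(ma_j-)\le i_j(m)+\nu_j(m)-2 . $$
By Lemma 2.1, $\hi_j/a_j=\Lambda$ and $2d(ma_j+)\le\Lambda ma_j+n$. This applies at every
jump of $d$, so $2d(t)\le\Lambda t+n$ for all $t$. Taking $j=1$ shows that
$\Lambda=\sum_i\beta_i$. Since $\Omega(t)\ge(t-1)/2$, we have $2d^*(t)\ge\Lambda t-n$, and
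(i) follows.

(ii) For $\ell=1$ both sides equal $1$. Let $\ell$ be an odd prime. The $\Z_\ell$-fixed
part of an invariant Gromoll--Meyer pair of $y_1^\ell$ is such a pair for $y_1$. By
Smith's inequality, $C_*(y_1^\ell;\F_\ell)\ne0$. Its Euler characteristic vanishes, so its
dimension is at least two.

This group is a summand of $H_*(X_{\ell+},X_{\ell-};\F_\ell)$. By Proposition 4.1, the
latter is either zero or two-dimensional, in degrees $2d(\ell-)$ and $2d(\ell+)-1$. So the
two groups coincide, and Lemma 3.1(ii) gives $2d(\ell+)\le i_1(\ell)+\nu_1(\ell)$. Now
use (\ref{4.5}).\hb

For admissible $m$ the critical orbit $y_1^m$ is non-degenerate. Let $V_m$ be its negative
space, a representation of $\Z_m$ of dimension $2d(m-)$. The boundary of a descending
disc gives a $\Z_m$-equivariant map $\phi_m:S(V_m)\to X_{m-}$. We call an admissible $m$
{\it good} if $X_{m-}$ is an integral homology sphere and $\phi_m$ has degree $\pm1$. The
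number $m=1$, for which both spaces are empty, counts as good.

Degenerate orbits may create $2$-torsion in the sublevel sets, and (\ref{3.1}) gives no
control over it. The next lemma locates levels where this cannot interfere.

\st{Lemma 4.4.} {\it If $T$ is a recurrent integer, then $T-1$ and $T+1$ are good.}

{\bf Proof.} Here $m_1=T$; write $N=N_1$. By (\ref{4.1}), the critical levels nearest to
$T$ are $T\pm1$, and they contain only $y_1^{T\pm1}$. By Lemma 2.2 and Proposition 4.2,
$i_1(T+1)=2N$ and $i_1(T-1)=2N-2$. So $d$ jumps from $N-1$ to $N$ at $T-1$, and from $N$
to $N+1$ at $T+1$. Fix a field $\F$.

{\bf Claim.} {\it No other upper iterate has $C_{2N}\ne0$, and no other lower iterate has
$C_{2N-1}\ne0$.}

For such an iterate of $y_j$ we have $N_j=N$ by (b). By Lemma 2.2, the degree in question
is then the bottom of its range (upper case) or the top of its range (lower case). By
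Lemma 3.1(iii), $\bar C_*$ is nonzero in degree $2N$ or $2N-2$ respectively. The iterate
would thus cause one of the two jumps already caused by $y_1^{T\pm1}$. This proves the
claim.

By the claim and Lemma 3.2, as in the proof of Proposition 4.1,
$$ \tilde H_{2N-1}(X_{(T+1)+};\F)=0,\qquad\tilde H_{2N-1}(X_{(T-1)-};\F)=0 . $$
Recall that $X_T$ is a homology $(2N-1)$-sphere. For $m=T\pm1$, the group
$H_*(X_{m+},X_{m-};\F)$ has one generator in degree $i_1(m)$, namely the descending disc,
and one in degree $i_1(m)+1$.

For $m=T+1$, the first vanishing shows that the boundary of the disc generates
$H_{2N-1}(X_T;\F)$. For $m=T-1$, the second shows that
$H_{2N-1}(X_T;\F)\to H_{2N-1}(X_T,X_{m-};\F)$ is an isomorphism. The exact sequence of the
pair then shows that $\tilde H_*(X_{m-};\F)$ is one-dimensional and is generated by the
boundary of the disc. As $\F$ is arbitrary, both numbers are good.\hb

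\section{Proof of the main results}

We first turn good levels into congruences. For admissible $m$ the points $k/m$ are not
jump points of $\delta$, so the exponents below are integers.

\st{Lemma 5.1.} {\it Let $p$ be an odd prime and suppose that $m'$ and $m=pm'$ are good.
Then}
$$ \prod_{k\in\Z/m\Z,\ p\nmid k}k^{\,\delta(k/m)}\equiv\pm1\pmod p . $$

{\bf Proof.} Let $R$ be $\Z$ or $\Z_{(p)}$, and let $X$ be a finite dimensional
$S^1$-space with the $R$-homology of $S^{2d-1}$. If $CX$ is the cone on $X$, then
$H^*_{S^1}(CX,X;R)$ is free over $R[u]$ on a Thom class $t_X$ of degree $2d$. The
restriction of $t_X$ to the vertex is $e(X)u^d$, which defines $e(X)\in R$ up to a unit.

Suppose that $Y=X^{\Z_p}$ has the $R$-homology of $S^{2d'-1}$. Then $t_X$ restricts to
$\kappa u^{d-d'}t_Y$, and $e(X)=\kappa\,e(Y)$. The localization theorem for $\Z_p$ shows
that $\kappa$ is prime to $p$.

Take $X=X_a$ with $a$ regular. By (\ref{3.1}), $e(Y)=p^{d(a/p)}e(X_{a/p})$. By
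Proposition 4.1 and induction, the $p$-adic valuation of $e(X_a)$ is
$\sum_{s\ge1}d(a/p^s)$ for every odd prime $p$. If $X_a$ is an integral homology sphere,
the same argument with the free action of $\Z_2$ shows that $e(X_a)$ is odd. Comparing
valuations by means of (\ref{4.3}), we obtain in that case
$$ e(X_a)=\pm\prod_{j,r}\Big(\prod_{l\ {\rm odd},\ 0<l<a\rho_{j,r}}l\Big)^{\varepsilon_{j,r}} . $$
Now let $X=X_{m-}$, so that $Y\cong X_{m'-}$. Both are integral homology spheres. Dividing
$e(X)$ by $e(Y)$ removes the factors with $p\mid l$, and putting $l=m-2k$ gives
\begin{equation}\label{5.1}
\kappa=\pm\prod_{0<k<m/2,\ p\nmid k}(m-2k)^{\,g(k/m)} .
\end{equation}

On the domain of $Q_{k/m}$, translation by a full period of $y_1$ acts by
$e^{2\pi\ii\cdot2k/m}$. This translation is the generator of $\Z_m\subset S^1$. So, as a
real representation, $V_m$ is the sum over $0<k<m/2$ of $b_1(k/m)$ planes of weight
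$m-2k$. The Euler class of the part of $V_m$ moved by $\Z_p$ is therefore
$\kappa'u^{d-d'}$, where $\kappa'$ is given by (\ref{5.1}) with $g$ replaced by
$\bar b_1$.

The map $\phi_m$ has degree $\pm1$. So does its $\Z_p$-fixed part, which is the boundary
of a descending disc of $y_1^{m'}$. Hence in $\Z_p$-equivariant cohomology mod $p$, the
classes $t_X$ and $t_Y$ pull back to the Thom classes of $V_m$ and $V_m^{\Z_p}$, up to
sign. Thus $\kappa'\equiv\pm\kappa\pmod p$, that is,
$$ \prod_{0<k<m/2,\ p\nmid k}(-2k)^{\,\delta(k/m)}\equiv\pm1\pmod p . $$
The exponents add up to $\frac12(B_m(\delta)-B_{m'}(\delta))=0$, so the factor $-2$
cancels. Since $\delta$ is even, squaring gives the lemma.\hb

The {\it distribution relations} are the odd measures
$$ D_k(\th)=\sum_{k\varphi=\th}\langle\varphi\rangle-\langle\th\rangle,\qquad
k\ge1,\quad\th\in\R/\Z . $$
If $\eta$ is a step function with $d\eta=\langle\th\rangle$, then $D_k(\th)$ is the
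derivative of $\eta(k\,\cdot)-\eta$. This function has integral zero, and $B_m$ vanishes
on it whenever $m$ is prime to $k$. We use the odd part of a theorem of Koblitz and Ogus
\cite{KO}:

{\it Let $\sum\sigma(\th)\langle\th\rangle$ be supported on $\frac1N\Z/\Z$ and have
rational coefficients. If $\sum\sigma(\th)\saw{m\th}=0$ for all $m$ prime to $N$, then it
is a rational linear combination of distribution relations.}

\st{Lemma 5.2.} {\it There are an integer $c_0\ge1$, finitely many primes $\ell$, and step
functions $\eta_\ell$, integer valued off their jump points, such that $\eta_\ell(0)=0$
and
\begin{equation}\label{5.2}
c_0\,\delta(\th)=\sum_\ell\big(\eta_\ell(\ell\th)-\eta_\ell(\th)\big).
\end{equation}
Moreover, if $d\delta=\sum\sigma(\th)\langle\th\rangle$, then
$\sum_{\th\in L}\sigma(\th)\saw\th=0$ for each equivalence class $L$ of irrational
numbers.}

{\bf Proof.} For each class $L$ that contains jump points of $\delta$, choose $\th_L$ so
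that each of these points has the form $\pm(k\th_L+r)$ with $k\in\Z$, $k\ge1$, and
$r\in\Q$. Adding multiples of the relations $D_k$, we replace the part of $d\delta$ in $L$
by a finite sum $\sum_r\sigma_{L,r}\langle\th_L+r\rangle$ over $r\in\Q/\Z$. This does not
change $\sum_{\th\in L}\sigma(\th)\saw\th$.

Let $K'$ be a multiple of $K$, of all the $k$ used, and of all denominators that occur.
For $m$ prime to $K'$, Proposition 4.2 and (\ref{2.1}) give
\begin{equation}\label{5.3}
\sum_L\sum_r\sigma_{L,r}\saw{m\th_L+mr}+\sum_{\th\in\Q/\Z}\sigma(\th)\saw{m\th}=0 .
\end{equation}
Restrict to $m\equiv1\pmod{K'}$. Then the last sum is constant, and the $L$-th sum is
$f_L(m\th_L)$ with $f_L(x)=\sum_r\sigma_{L,r}\saw{x+r}$. For $L\ne L'$ the pair
$(m\th_L,m\th_{L'})$ is equidistributed in the two-torus.

Multiply (\ref{5.3}) by $e^{-2\pi\ii sm\th_L}$, with $s\in\Z\setminus\{0\}$, and average
over $m$. We find that the $s$-th Fourier coefficient of $f_L$ vanishes. So $f_L$ has no
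jumps, and all $\sigma_{L,r}$ are zero. This proves the last assertion of the lemma.

Now (\ref{5.3}) and the theorem of Koblitz and Ogus show that $d\delta$ is a rational
combination of distribution relations. As $\int\delta=0$, the function $\delta$ is a
rational combination of functions $\eta(k\,\cdot)-\eta$. Telescoping reduces to prime
$k$. Clearing denominators and subtracting constants gives (\ref{5.2}).\hb

\st{Proposition 5.3.} {\it We have} $\displaystyle\sum_{s\ge1}2^{-s}B_{2^s}(\delta)=0$.

{\bf Proof.} Put $h_\ell=\int\eta_\ell$ and $A_\ell(m)=B_m(\eta_\ell)$. Enlarge $K$ so that
it is divisible by the primes $\ell$ in (\ref{5.2}) and by the denominators of the
rational jump points of the $\eta_\ell$. Add $1/K$, the $h_\ell$ and all jump points of
the $\eta_\ell$ to $\Xi$. Then $A_\ell(m)$ is an integer for admissible $m$.

Fix $\ep>0$ small enough for Lemma 4.4 and for the estimates below. Since $A_\ell(1)=0$,
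formula (\ref{2.1}) gives, for every $\ep$-recurrent integer $T$,
\begin{equation}\label{5.4}
A_\ell(T\pm1)=Th_\ell+O(\ep).
\end{equation}

Suppose that $m'$ and $m=pm'$ are good, with $p$ prime. Multiplication by $\ell$ permutes
the residues $k$ mod $m$ with $p\nmid k$. Hence
$$ \prod_{p\nmid k}k^{\,\eta_\ell(\ell k/m)-\eta_\ell(k/m)}\equiv
\ell^{-(A_\ell(m)-A_\ell(m'))}\pmod p . $$
By Lemma 5.1 and (\ref{5.2}),
\begin{equation}\label{5.5}
\prod_\ell\ell^{\,A_\ell(m)-A_\ell(m')}\equiv\pm1\pmod p .
\end{equation}

Let $\Gamma$ be the closure of $\{(T\xi)_{\xi\in\Xi}\mid T\in\Z\}$ in $(\R/\Z)^\Xi$. Let
$\Gamma_0$ be its identity component and $K''$ the index of $\Gamma_0$. Vinogradov's
theorem \cite{Vin} says that $p\alpha$ is equidistributed mod $1$, for irrational
$\alpha$, as $p$ runs through the primes of a reduced residue class. By Weyl's criterion,
the points $((p+1)\xi)_\xi$ with $p\equiv-1\pmod{K''}$ are equidistributed in $\Gamma_0$.

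So the set $\cal P$ of primes $p$ for which $p+1$ is $\ep/2$-recurrent is infinite. Every
$p\in\cal P$ is good by Lemma 4.4, and (\ref{5.5}) with $m'=1$ reads
\begin{equation}\label{5.6}
\prod_\ell\ell^{\,A_\ell(p)}\equiv\pm1\pmod p .
\end{equation}

{\bf Claim 1.} {\it Every $h_\ell$ is rational.}

Let $v\in\Z^\Xi$ be tangent to $\Gamma_0$, and let $v_\ell$ be its coordinate
corresponding to $h_\ell$. Let $p\in\cal P$ be large. Since $v/p\in\Gamma_0$, there is a
large integer $T$ such that each coordinate of $(T\xi)_\xi$ is within $\ep/(4p)$ of that
of $v/p$, modulo $1$. Then $T$ and $T'=pT+p+1$ are both $\ep$-recurrent. So $m'=T+1$ and
$m=pm'=T'-1$ are good.

Write $Th_\ell=k_\ell+v_\ell/p+O(\ep/p)$ with $k_\ell\in\Z$. Applying (\ref{5.4}) to $T$,
$T'$ and $p+1$ gives
$$ A_\ell(m')=k_\ell,\qquad A_\ell(m)=pk_\ell+v_\ell+A_\ell(p). $$
By (\ref{5.5}), (\ref{5.6}) and Fermat's theorem,
$\prod_\ell\ell^{v_\ell}\equiv\pm1\pmod p$. This holds for infinitely many $p$, so all
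$v_\ell$ vanish. Such vectors $v$ span the tangent space of $\Gamma_0$. Hence the
coordinate corresponding to $h_\ell$ is trivial on $\Gamma_0$, which proves Claim 1.

{\bf Claim 2.} {\it Every $h_\ell$ is zero.}

Let $D$ be a common denominator of the $h_\ell$, and decrease $\ep$ below $1/D$. For
$p\in\cal P$ the number $(p+1)h_\ell$ is then an integer, and it equals $A_\ell(p)$ by
(\ref{5.4}). Raise (\ref{5.6}) to the power $D$ and use Fermat's theorem. We get
$\prod_\ell\ell^{\,2Dh_\ell}\equiv\pm1\pmod p$ for infinitely many $p$, which proves
Claim 2.

Finally, apply $B_{2^s}$ to (\ref{5.2}). The terms with $\ell$ odd vanish, so
$c_0B_{2^s}(\delta)=2A_2(2^{s-1})-A_2(2^s)$, where $\eta_2=0$ if the prime $2$ does not
occur. Therefore
$$ c_0\sum_{s\ge1}2^{-s}B_{2^s}(\delta)=A_2(1)-\lim_{s\to\infty}2^{-s}A_2(2^s)=-h_2=0 . $$
The proof is complete.\hb

{\bf Proof of Theorem 1.1.}

We may assume that $\T_s(\Sg)$ is finite and use the notation above. Put
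$\Delta_k=d(2^k)-d^*(2^k)$. The functions $d$ and $d^*$ agree on $(0,1]$. So (\ref{4.2}),
(\ref{4.3}), (\ref{4.4}) and Proposition 4.2 give
$$ B_{2^s}(\delta)=n-q_*-2\sum_{k=1}^{s-1}\Delta_k . $$
By (\ref{4.3}) and $\int\delta=0$, the $\Delta_k$ are bounded. Proposition 5.3 therefore
becomes
\begin{equation}\label{5.7}
n=q_*+\sum_{k\ge1}2^{1-k}\Delta_k .
\end{equation}

For $k=1,2,3,4,5$ put $\ell_k=1,3,7,13,31$ respectively. By Lemma 4.3(ii), $\Delta_k$ is
at most the increase of $d$ from $\ell_k+$ to $2^k$ minus that of $d^*$. A jump of $d$
caused by $y_1$ occurs at an odd integer. There it is offset by the jump of the summand
$\Omega(t\beta_1)=\Omega(t)$ of $d^*$.

For $j\ge2$, consecutive odd iterates of $y_j$ have levels $2a_j>2$ apart. So $y_j$ causes
at most one jump in $(\ell_k,2^k]$ when $k\ne4$, and at most two in $(13,16]$. Using also
Lemma 4.3(i), we obtain
$$ \Delta_1,\Delta_2,\Delta_3,\Delta_5\le q-1,\qquad\Delta_4\le2(q-1),\qquad
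\Delta_k\le n\quad(k\ge6). $$
Inserting these bounds and (\ref{4.2}) in (\ref{5.7}) gives
$$ n\le q+\Big(1+\frac12+\frac14+\frac28+\frac1{16}\Big)(q-1)+\frac n{16} . $$
This is $49q\ge15n+33$. The second assertion follows because $15/49>3/10$.\hb

{\bf Proof of Theorem 1.3.}

By Proposition 4.2,
$$ d\delta=\sum_{i=2}^n\langle\th_i\rangle-
\sum_{j,r}\varepsilon_{j,r}\Big\langle\frac{1-\rho_{j,r}}2\Big\rangle . $$
Let $L$ be a class containing some $\th_i$. Since $0<\th_i<\frac12$, we have
$\sum_{\th_i\in L}\saw{\th_i}<0$. By the last assertion of Lemma 5.2, $L$ must also
contain some number $(1-\rho_{j,r})/2$, and hence it contains $1/a_j$. Here $j\ne1$,
because $a_1=1$ is rational. Different classes give different indices $j$, so
$q\ge\varrho+1$.\hb

\end{document}
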